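# Finite-time blow-up for the BGK equation and for the Boltzmann equation with Maxwell molecules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth solutions of the BGK equation with state-dependent collision frequency $\nu$ whose density becomes infinite in finite time. The original monatomic model, $\nu=\rho$, blows up in every sufficiently high dimension. So does the classical Boltzmann equation for cutoff Maxwell molecules. In three dimensions we prove blow-up for the monatomic BGK model with $\nu=\rho T$. We also prove it for the polyatomic BGK model with $\nu=\rho$ and the polyatomic Maxwell-molecule Boltzmann equation, for all but a discrete set of internal degrees of freedom $\delta>6$. In three dimensions the blow-up data are dense in the norm of mass and energy.

## 1. Introduction

### 1.1 The equations

A molecule has velocity $v\in\mathbb R^n$, $n\ge3$, and $\delta\ge0$ internal degrees of freedom. If $\delta=0$ (monatomic gas), put $z=v$, $I=0$ and $dz=dv$. If $\delta>0$ (polyatomic gas [1,5]), put $z=(v,I)$ with $I>0$, and $dz=I^{\delta/2-1}dv\,dI$. Set
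$$\ell=n+\delta,\qquad \gamma=1+2/\ell,\qquad \mathfrak e=|v|^2/2+I.$$
The fields and the Maxwellian of $f(t,x,z)$ are defined by
$$\Big(\rho,\ \rho u,\ \tfrac\rho2(|u|^2+\ell T)\Big)=\int(1,v,\mathfrak e)f\,dz,\qquad M[f]=c_{n,\delta}\,\rho T^{-\ell/2}e^{-(|v-u|^2/2+I)/T},$$
where $c_{n,\delta}$ makes $\int M[f]\,dz=\rho$. We study
$$\mathsf Df:=\partial_tf+\sum_{l\le d}v_l\partial_lf=Q(f),\qquad x\in\mathbb T^d,\quad d\le n.\tag{1.1}$$
A solution with $d<n$ is a solution on $\mathbb T^n$ that does not depend on the last $n-d$ variables. We consider two collision operators.

**BGK.** Here $Q(f)=\nu(M[f]-f)$ with $\nu=\rho^aT^b$.

**Boltzmann with Maxwell molecules** ($\delta=0$ or $\delta\ge2$). Here $Q(f)=Q(f,f)$, where
$$Q(f,g)=\frac12\iint B\,(f'g'_*+g'f'_*-fg_*-gf_*)\,d\pi\,dz_*.$$
The probability measure $d\pi(z',z_*')$ is $dz'dz_*'$ conditioned on $v'+v_*'=v+v_*$ and $\mathfrak e'+\mathfrak e_*'=\mathfrak e+\mathfrak e_*$. The kernel $B(z,z_*,z',z_*')$ lies between two positive constants. It is invariant under exchange of the two particles and of the incoming and outgoing pairs. For $\delta=0$, $\pi$ is the uniform measure on scattering directions, so this includes the classical kernels $B=B(\cos\theta)$ with these bounds. For $\delta\ge2$ it is the Borgnakke–Larsen model of [5]. For this operator we set $a=1$, $b=0$, $\nu=\rho$.

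Let $\mathscr S$ be the set of smooth $f(x,z)\ge0$ with $\rho>0$, all of whose derivatives decay faster than every power of $\mathfrak e$. A *regular solution* is a nonnegative solution with $\rho>0$ that is continuous in time with values in every space
$$\mathcal X^{m,N}=H^m\big(\mathbb T^d;L^2((1+\mathfrak e)^Ndz)\big).$$
Data in $\mathscr S$ have a unique local regular solution (Lemma 5).

### 1.2 Previous results

For constant $\nu$, the BGK equation has unique global solutions for large data (Perthame–Pulvirenti [18]). Choi, Lee and Yun [8] constructed strong solutions of a Navier–Stokes–BGK system with $\nu=\rho$. They pointed out that global existence of strong solutions with nonconstant collision frequency is open even for the BGK equation alone. It is known near equilibrium [20], for small relative entropy [3], and near vacuum [17]. For $\nu=\rho$ and large data, Choi and Song [9] obtained renormalized solutions in a slab. I know of no previous finite-time blow-up of the density for a BGK equation with smooth data.

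Blow-up was recently proved for two three-dimensional monatomic equations with *very hard* potentials, that is, with kinetic exponent in $(\sqrt3,2]$. Bedrossian, Chen, Gualdani, Ji, Vicol and Yang [4] treated the Landau equation. Jiang, Shao, Wei, Zhang and Zhou [13] treated the cutoff Boltzmann equation. Both works lift the Euler implosions of [19], which belong to the family discovered by Merle, Raphaël, Rodnianski and Szeftel [15]. Their range lies beyond hard spheres (exponent $1$) and Maxwell molecules (exponent $0$). Golding, Henderson and Silvestre [10] showed that these implosions cannot be lifted below exponent $\sqrt3$.

### 1.3 Results

**Theorem 1.** *In each of the following cases there are data in $\mathscr S$ whose regular solution satisfies $\rho(t,0)\to\infty$ in finite time.*

**(A)** *$\delta=0$ and $d=n$ is sufficiently large. The equation is BGK with $\nu=\rho$, or Boltzmann with Maxwell molecules.*

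**(B)** *$\delta=0$ and $d=n=3$. The equation is BGK with $3a+2b>3+\sqrt3$. This includes the constant-viscosity law $\nu=\rho T$.*

**(C)** *$d=n=3$, and $\delta>0$ lies outside a fixed, possibly empty, set with no accumulation point in $(0,\infty)$. The equation is BGK with*
$$2(a\ell+2b)>\ell+2\sqrt\ell+3,\tag{1.2}$$
*or Boltzmann with Maxwell molecules and $\delta>6$. Condition (1.2) holds for $\nu=\rho$ if $\delta>6$, and for the hard-sphere law $\nu=\rho\sqrt T$ if $\delta>2\sqrt2$.*

*In cases (B) and (C), such data are dense in $\mathscr S$ for the norm of $L^1((1+\mathfrak e)\,dx\,dz)$.*

The case $d=n=3$, $\delta=0$, $\nu=\rho$ remains open, and the fluid coupling of [8] is not treated here. The solutions in (A) depend on five space variables.

Theorem 1 follows from a lifting theorem and a new Euler profile. A *profile* is a number $r>1$ together with smooth functions $U:\mathbb R^d\to\mathbb R^d$ and $\Sigma:\mathbb R^d\to(0,\infty)$ such that
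$$(r-1)U+(y+U)\cdot\nabla U+\ell\,\Sigma\nabla\Sigma=0,\qquad (r-1)\Sigma+(y+U)\cdot\nabla\Sigma+\ell^{-1}\Sigma\operatorname{div}U=0,\tag{1.3}$$
$$|\nabla^jU|+|\nabla^j\Sigma|\lesssim_j\langle y\rangle^{1-r-j},\qquad \Sigma\gtrsim\langle y\rangle^{1-r},\qquad 1+\xi\cdot\nabla U\,\xi-|\nabla\Sigma|\ge\eta\tag{1.4}$$
for all $j\ge0$, all unit vectors $\xi$, and some $\eta\in(0,1)$. For $t<0$ put
$$\Lambda=(r|t|)^{1/r}=e^{-s},\qquad y=x/\Lambda,\qquad\text{so that}\quad ds/dt=\Lambda^{-r}.$$
Then
$$u_E=\Lambda^{1-r}U(y),\qquad T_E=\gamma^{-1}\Lambda^{2-2r}\Sigma(y)^2,\qquad \rho_E=T_E^{\ell/2}$$
solve the compressible Euler equations with pressure $\rho T$ and adiabatic exponent $\gamma$.

**Theorem 2 (lifting).** *Suppose there is a profile with*
$$\kappa:=(a\ell+2b)(r-1)-r>0.$$
*Let $f_\circ\in\mathscr S$ and let $\sigma>0$ be small. There is $\beta>0$ such that, for all $t_0<0$ close to $0$, equation (1.1) has a regular solution on $[t_0,0)$ with the following properties.*

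1. *$f(t_0)\in\mathscr S$, and $f(t_0)=f_\circ$ for $|x|\ge2\sigma$. For $|x|\le2\sigma$ we have $\int(1+\mathfrak e)f(t_0)\,dz\le C|x|^{-(\ell+2)(r-1)}$, with $C$ independent of $\sigma$ and $t_0$.*
2. *For $|x|\le\sigma$,*
$$\Big|\frac\rho{\rho_E}-1\Big|+\frac{|u-u_E|}{\sqrt{T_E}}+\Big|\frac T{T_E}-1\Big|\lesssim(\Lambda+|x|)^\beta.$$
*For $|x|\ge\sigma$ the fields stay bounded.*

*In particular, $\rho(t,0)\sim c\,|t|^{-\ell(r-1)/r}$ as $t\uparrow0$, with $c>0$.*

**Theorem 3 (new profiles).** *For $d=5$ and every sufficiently large real $\ell$ there is a profile with $4/3<\ell(r-1)<2$.*

*Proof of Theorem 1.* For (A), use Theorem 3 with $\ell=n$. Then $\kappa>1/3-2/n>0$, and Theorem 2 applies with $d=5$.

For (B) and (C) we use the following known result. For $d=3$ there are profiles satisfying (1.3)–(1.4) with $r$ smaller than, and arbitrarily close to,
$$r_*=1+2(1+\sqrt\ell)^{-2}.$$
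For $\ell=3$ this is [19, Theorem 1.1]. For $\ell>3$ outside a set with no accumulation point in $(3,\infty)$, the profiles are constructed in [15], and (1.4) is established in [15] and [7]; see [7, §1.3]. The function $S$ of [7,19] is $\ell\Sigma$.

Condition (1.2) says that $a\ell+2b>r_*/(r_*-1)$, so $\kappa>0$ for some profile. For $\ell=3$ it is the condition in (B). Finally $(\ell+2)(r-1)<2<d$, so $f(t_0)\to f_\circ$ in the stated norm as $\sigma\to0$. ∎

The constructions in [15,19] involve a numerical check. Part (A) does not use them.

### 1.4 Method

At distance $\lambda$ from the singularity the Knudsen number is $\lambda^\kappa$, so the gas should follow the Euler flow, as in [4,13]. We use the macro–micro decomposition of [14]. Damping of high derivatives and a Brouwer argument for the unstable modes come from [15,7]. The combined unknown $h$ of Section 4, and the use of a Gaussian weight with a polynomial tail, appear in [13].

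In [13], transport of the weight produces a term that grows like $|v|$. It is absorbed because the collision frequency grows faster than $|v|$. Here the collision frequency does not grow with $|v|$, and fast particles cross many spatial scales without colliding. We use the phase-space weight (3.1), which drops its spatial factor at large velocities. Its logarithmic derivative along free transport is bounded uniformly in $v$.

## 2. Background and unknowns

Sections 2–5 prove Theorem 2. Throughout, $-1\le t<0$, and repeated spatial indices are summed. The parameters are chosen in the order
$$m\ge3d,\qquad \beta\in(0,\min(1,\kappa/4)),\qquad K,\qquad N,\qquad \varepsilon,\qquad t_0.$$
The symbol $C_0$ denotes constants depending only on the equation, the profile, $f_\circ$ and $\sigma$. Other constants may depend on $m,\beta,K,N$, but never on $\varepsilon$ or $t_0$.

### 2.1 The background and the length scale

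Let $0\le\chi\le1$ be smooth, equal to $1$ for $|x|\le\sigma$ and to $0$ for $|x|\ge2\sigma$. Let $M_E$ be the Maxwellian with fields $(\rho_E,u_E,T_E)$. Put
$$\bar f=\chi M_E+(1-\chi)f_\circ,\qquad \bar g=\bar f-M[\bar f].$$
Let $(\bar\rho,\bar u,\bar T)$ be the fields of $\bar f$, and put $\bar c=\sqrt{\gamma\bar T}$. On $|x|\ge\sigma$, the fields $\bar\rho$ and $\bar T$ are bounded above and below up to $t=0$. The function $\bar g$ vanishes for $|x|\le\sigma$. All $x$-derivatives of $\bar g$ and $\mathsf D\bar g$ decay rapidly in $\mathfrak e$, uniformly in $(t,x)$.

Write $R=|y|$ and
$$\mathfrak g(y)=\max\Big\{0,\ |\nabla\Sigma|-\min_{|\xi|=1}\xi\cdot\nabla U\xi\Big\}\le1-\eta.$$
Choose $C_1$ so that $|U|+\Sigma\le C_1R^{1-r}$ and $\mathfrak g\le C_1R^{-r}$ for $R\ge1$. Put $C_2=2C_1+1$ and $R_0=(2C_2)^{1/r}$. Then $|U|+\Sigma\le R/4$ for $R\ge R_0$.

Define $\Phi$ by $\Phi(0)=1$ and $R\Phi'/\Phi=\chi_1(R)(1-C_2R^{-r})$. Here $\chi_1$ increases smoothly from $0$ on $[0,R_0]$ to $1$ on $[2R_0,\infty)$. Set
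$$\lambda=\Lambda\Phi(|x|/\Lambda),\qquad \vartheta=\langle|x|/\Lambda\rangle^{-r}.$$
In these two formulas $|x|$ is extended from $|x|\le\sigma$ to a function on $\mathbb T^d$ that is smooth and positive away from $0$. Then
$$\lambda\asymp\Lambda+|x|,\qquad \bar T\asymp\lambda^{2-2r},\qquad \bar\rho\asymp\bar T^{\ell/2},\qquad|\bar u|\lesssim\lambda^{1-r},\qquad 0<\vartheta\le1.$$
In these bounds each $x$-derivative costs $\lambda^{-1}$ and a $t$-derivative costs $\lambda^{-r}$. For the fields, the latter follows from the Euler equations.

Put $\mathsf D^+\phi=\partial_t\phi+\bar u\cdot\nabla\phi+\bar c|\nabla\phi|$. There is $\eta_1>0$ such that
$$\mathsf D^+\log\lambda+\Lambda^{-r}\mathfrak g\le-\eta_1\lambda^{-r}\quad(|x|\le\sigma),\qquad \mathsf D^+\vartheta\le-\eta_1\lambda^{-r}\quad(R_0\Lambda\le|x|\le\sigma).\tag{2.1}$$
Indeed, $\Lambda^r$ times the first expression is at most $-1+(R+|U|+\Sigma)\Phi'/\Phi+\mathfrak g$. This is at most $-\eta$ for $R\le R_0$ and at most $-R^{-r}$ for $R\ge R_0$. The second inequality follows from $|U|+\Sigma\le R/4$.

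### 2.2 Fluid and kinetic unknowns

Describe the fields of $f$ by $w=(w_0,w',w_S)\in\mathbb R^{n+2}$, where
$$w_0=\frac1{\sqrt\gamma}\log\frac{\rho T}{\bar\rho\bar T},\qquad w'=\frac{u-\bar u}{\sqrt{\bar T}},\qquad w_S=\frac1{\sqrt{1+\ell/2}}\Big(\frac\ell2\log\frac T{\bar T}-\log\frac\rho{\bar\rho}\Big).$$
Thus $M:=M[f]=\mathcal M(t,x,w,z)$ for an explicit function $\mathcal M$. For $|w|\le1$,
$$\nu\asymp\lambda^{-r-\kappa}.$$
Write $f=M+\bar g+g$. Call a function *microscopic* if its integrals against $1,v,\mathfrak e$ vanish. The functions $\bar g$, $g$ and their $(t,x)$-derivatives are microscopic.

Let $\mathsf S^\alpha$ be the class of functions of $(t,x,w)$, $|w|\le1$, with $|\nabla_x^i\nabla_w^j\phi|\lesssim_{i,j}\lambda^{\alpha-i}$. Let $\mathsf P^\alpha$ be the polynomials in $(v/\sqrt{\bar T},I/\bar T)$ with coefficients in $\mathsf S^\alpha$. Then
$$\log\mathcal M\in\mathsf P^0,\qquad\psi:=\nabla_w\log\mathcal M\in\mathsf P^0,\qquad\Xi:=(\mathsf D\log\mathcal M)\big|_{w\text{ fixed}}\in\mathsf P^{-r}.$$
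The components of $\psi$ form a basis of $\operatorname{span}\{1,v,\mathfrak e\}$. Gaussian integration gives
$$\int\psi\otimes\psi\,M\,dz=\rho H,\qquad\int v_l\,\psi\otimes\psi\,M\,dz=\rho HA^l,\tag{2.2}$$
$$H=\operatorname{diag}\big(1,(\bar T/T)\mathrm{Id},1\big),\qquad \xi_lA^lV=(u\cdot\xi)V+\bar c\,\big(\xi\cdot V',\,(T/\bar T)V_0\,\xi,\,0\big).$$

Put $\mathcal Lk=\nu k$ for BGK and $\mathcal Lk=-2Q(M,k)$ for Boltzmann. Equation (1.1) becomes
$$\mathsf Dg+M\psi\cdot\mathsf Dw+\mathcal Lg=-M\Xi+\mathcal Q,\qquad \mathcal Q=-\mathsf D\bar g-\mathcal L\bar g+Q(g+\bar g,g+\bar g).\tag{2.3}$$
The quadratic term is absent for BGK. Integrating against $\psi$ gives
$$\partial_tw+A^l\partial_lw+\mathcal B+\Gamma=0,\tag{2.4}$$
$$\mathcal B=(\rho H)^{-1}\!\int\psi\,(M\Xi+\mathsf D\bar g)\,dz\in\mathsf S^{-r},\qquad\Gamma=(\rho H)^{-1}\!\int\psi\,v_l\partial_lg\,dz.$$
For $|x|\le\sigma$ the background solves the Euler equations, so $\mathcal B(t,x,0)=0$ there.

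Let $\bar A^l$ be $A^l$ at $w=0$. The matrix $\xi_l\bar A^l$ is symmetric, with eigenvalues $\bar u\cdot\xi$ and $\bar u\cdot\xi\pm\bar c|\xi|$. For any function $Y=(Y_0,Y',Y_S)$,
$$\partial_iY\cdot(\partial_i\bar A^l)\partial_lY=\partial_i\bar u_l\,\partial_iY\cdot\partial_lY+2\partial_i\bar c\,\partial_iY_l'\,\partial_lY_0+\partial_i\bar c\,\big[\partial_i(Y_0\partial_lY_l')-\partial_l(Y_0\partial_iY_l')\big].\tag{2.5}$$
For $|x|\le\sigma$, the sum of the first two terms is at least $-\Lambda^{-r}\mathfrak g|\nabla Y|^2$.

## 3. Weights and collision estimates

Put $\varpi=\lambda^{-2\beta-d}$, $W_0=\varpi e^{K\vartheta}$, and $W_j=\varpi\lambda^{2j}$ for $1\le j\le m$. With $N_j=N-j/(r-1)$, define
$$\frac1{\Theta_j}=\frac{\rho M}{W_j}+(\bar T+\mathfrak e)^{-N_j},\qquad 0\le j\le m.\tag{3.1}$$
Equivalently, $\Theta_j=W_j/(\rho\mu_j)$ with $\mu_j=M+\tau_j$ and $\tau_j=W_j\rho^{-1}(\bar T+\mathfrak e)^{-N_j}$. Write $\hat{\mathfrak e}=\mathfrak e/\bar T$. For $|w|\le1$,
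$$M\le C_0e^{-\hat{\mathfrak e}/C_0},\qquad\tau_j\asymp\lambda^{2p}(1+\hat{\mathfrak e})^{-N_j},\qquad 2p=(2N+\ell)(r-1)-2\beta-d.\tag{3.2}$$
The exponent $p$ does not depend on $j$. We take $N$ so large that $p\ge2\kappa$, that $N_m\ge2\ell+10$, and that Lemma 4 holds.

At each $(t,x)$ define
$$\langle h,k\rangle_j=\rho^{-1}\int hk\,\mu_j^{-1}dz,\qquad\|h\|_j^2=\langle h,h\rangle_j.$$
Then $\|h\|_j\lesssim\|h\|_i$ for $i\le j$. Also $\|\mathsf qM\|_j\lesssim1$ for each $\mathsf q\in\mathsf P^0$. If $|\mathsf q|\lesssim(1+\hat{\mathfrak e})^2$, Cauchy–Schwarz gives
$$\rho^{-1}\int|\mathsf qh|\,dz\lesssim\|h\|_j,\qquad \rho^{-1}\int|\mathsf qh|\frac{\tau_j}{\mu_j}\,dz\lesssim\lambda^p\|h\|_j.\tag{3.3}$$

**Lemma 4.** *Let $|w|\le1$ and let $N$ be large. There is $c_1>0$ such that, for microscopic $k$, the function $\mathcal Lk$ is microscopic and*
$$\|\mathcal Lk\|_j\lesssim\nu\|k\|_j,\qquad\langle\mathcal Lk,k\rangle_j\ge(c_1-C\lambda^p)\,\nu\|k\|_j^2.\tag{3.4}$$
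*For the Boltzmann operator,*
$$\|Q(h,k)\|_j\lesssim\nu\big(\|h\|_j\|k\|_m+\|h\|_m\|k\|_j\big).\tag{3.5}$$

*Proof.* For BGK there is nothing to prove. For Boltzmann, rescale $(v,I)$ by $(\sqrt{\bar T},\bar T)$. This extracts a factor $\bar T^{\ell/2}\asymp\nu$ from $Q$ and preserves the bounds on $B$. So we may assume that $\bar T=1$ and that the fields of $M$ lie in a fixed compact set. Then $\tau_j$ is a multiple of $(1+\mathfrak e)^{-N_j}$.

*Step 1: a pointwise bound for the gain term.* For a function $\Psi$ of two particles put $Q^+[\Psi](z)=\iint\Psi(z',z'_*)\,d\pi\,dz_*$. This is the density of one outgoing particle when the incoming pair has density $\Psi$. For $F_1,F_2\ge0$ we claim that, for $\mathfrak e'\ge1$,
$$Q^+[F_1(\mathfrak e)F_2(\mathfrak e_*)](z')\le C_0(1+\mathfrak e')^{1-\ell/2}\int_0^\infty F_1(\zeta)(1+\zeta)^{\ell/2-2}F_2^\sharp\big((\mathfrak e'-\zeta)_+\big)\,d\zeta,\tag{3.6}$$
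where $F_2^\sharp(\zeta)=\sup_{\zeta_*\ge\zeta}(1+\zeta_*)^{2\ell}F_2(\zeta_*)$.

Suppose $\delta=0$. The left side is radial, so it equals $c\,\mathfrak e'^{\,1-n/2}$ times the density of the outgoing energy. This energy is
$$\mathfrak e'=\tfrac12(\mathfrak e+\mathfrak e_*)+\tfrac14|v-v_*|\,(v+v_*)\cdot\mathsf n,$$
with $\mathsf n$ uniform on $S^{n-1}$. Since $n\ge3$, its density given $(v,v_*)$ is at most
$$C_0\big(|v-v_*||v+v_*|\big)^{-1}\le C_0\big((\mathfrak e+\mathfrak e_*)\sin\angle(v,v_*)\big)^{-1}.$$
The density vanishes unless $\mathfrak e+\mathfrak e_*\ge\mathfrak e'$, and $1/\sin\angle$ is integrable on $S^{n-1}$. Integrating against $F_1F_2\,dv\,dv_*$ gives (3.6).

Suppose $\delta\ge2$, and put $\mathsf E=|v-v_*|^2/4+I+I_*$. Given $(z,z_*)$, the density of $z'$ is
$$c\,\mathsf E^{1-\delta-n/2}\Big(\mathsf E-\big|v'-\tfrac{v+v_*}2\big|^2-I'\Big)_+^{\delta/2-1}\le c\,\mathsf E^{-\ell/2}\,\mathbf 1_{\mathfrak e+\mathfrak e_*\ge\mathfrak e'}.$$
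Since $1+\mathfrak e\le C_0(1+\mathsf E)(1+\mathfrak e_*)$, we have
$$\int(1+\mathfrak e_*)^{-\ell-1}\mathsf E^{-\ell/2}dz_*\le C_0\,\Omega(z),\qquad\Omega(z):=\big(1+\log_+I^{-1}\big)(1+\mathfrak e)^{-\ell/2}.\tag{3.7}$$
The image of $\Omega\,dz$ under $\mathfrak e$ has density at most $C_0(1+\mathfrak e)^{-1}$. Together with $1+\mathfrak e'\le(1+\mathfrak e)(1+\mathfrak e_*)$, this gives (3.6).

We deduce that
$$Q^+[\tau_j\otimes M]\le\frac{C_0}{N_j}\tau_j+C\lambda^{2p}M,\qquad Q^+[\mu_j\otimes\mu_m\,\mathbf 1_{\mathfrak e\ge\mathfrak e_*}]\lesssim\mu_j.\tag{3.8}$$
For the first bound, the range $\zeta\ge\mathfrak e'$ in (3.6) contributes at most $C_0\tau_j/N_j$. The range $\zeta<\mathfrak e'$ contributes $O(\tau_j/(1+\mathfrak e'))$. (Such a gain of $1/N$ goes back to Arkeryd [2].) For the second bound, use $Q^+[M\otimes M]=\rho M$ and
$$\mu_j\otimes\mu_m\le M\otimes M+C\tau_j\otimes(1+\mathfrak e)^{-2\ell}.$$
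The restriction $\mathfrak e\ge\mathfrak e_*$ limits the integral in (3.6) to $\zeta\ge\mathfrak e'/2$. For outgoing energies at most $1$, both bounds follow from the boundedness of $Q^+[(1+\mathfrak e+\mathfrak e_*)^{-2\ell}]$.

*Step 2: the bilinear bound.* Cauchy–Schwarz gives $Q^+[\Psi_1]^2\le Q^+[\Psi]\,Q^+[\Psi_1^2/\Psi]$, and $Q^+$ preserves integrals. Take
$$\Psi_1=|h|\otimes|k|\,\mathbf 1_{\mathfrak e\ge\mathfrak e_*},\qquad\Psi=\mu_j\otimes\mu_m\,\mathbf 1_{\mathfrak e\ge\mathfrak e_*}.$$
By (3.8), $\|Q^+[\Psi_1]\|_j\lesssim\|h\|_j\|k\|_m$. The region $\mathfrak e<\mathfrak e_*$ is symmetric, and the loss terms are bounded by (3.3). This proves (3.5), and hence the first bound in (3.4).

*Step 3: the spectral gap.* Let $\mathbb P$ be the orthogonal projection in $L^2(M\,dz)$ onto $\operatorname{span}\{1,v,\mathfrak e\}$. Then
$$\int\varphi\,\mathcal L(M\varphi)\,dz=\frac14\iiint BMM_*(\varphi+\varphi_*-\varphi'-\varphi_*')^2\,d\pi\,dz_*dz\ge C_0^{-1}\int M(\varphi-\mathbb P\varphi)^2dz.\tag{3.9}$$
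By comparison, translation and scaling, it suffices to check this for $B=1$ and $(\rho,u,T)=(1,0,1)$. For $\delta=0$ it is the classical spectral gap; see [16].

For $\delta\ge2$ we have $M^{-1}\mathcal L(M\varphi)=\varphi+\int M\varphi\,dz-2\int\mathsf k(z,z')\varphi(z')\,dz'$. The kernel $M(z)\mathsf k(z,z')$ is symmetric. By (3.7), $\mathsf k(z,z')\lesssim\Omega(z)e^{-(\mathfrak e'-\mathfrak e)_+/2}$. The squared Hilbert–Schmidt norm of $\mathsf k$ on $L^2(M\,dz)$ is therefore
$$\iint\mathsf k(z,z')\mathsf k(z',z)\,dz\,dz'\lesssim\int_0^\infty\!\!\int_0^\infty\frac{e^{-|\zeta-\zeta'|/2}}{(1+\zeta)(1+\zeta')}\,d\zeta\,d\zeta'<\infty.$$
So the operator is a nonnegative compact perturbation of the identity. Its kernel is the space of collision invariants, $\operatorname{span}\{1,v,\mathfrak e\}$ [5]. This proves (3.9).

*Step 4: coercivity.* Write $k=\mu_j\varphi$. Then
$$\rho\|k\|_j^2=\int M\varphi^2+\int\tau_j\varphi^2,\qquad\rho\langle\mathcal Lk,k\rangle_j=\int\varphi\,\mathcal L(M\varphi)+\int\varphi\,\mathcal L(\tau_j\varphi).$$
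Since $k$ is microscopic, $\int\psi M\varphi=-\int\psi\tau_j\varphi=O(\lambda^p\|k\|_j)$. By (3.9),
$$\int\varphi\,\mathcal L(M\varphi)\ge C_0^{-1}\int M\varphi^2-C\lambda^{2p}\|k\|_j^2.$$
In $\int\varphi\,\mathcal L(\tau_j\varphi)$, the loss term $\tau_j\varphi\iint BM_*$ contributes at least $C_0^{-1}\int\tau_j\varphi^2$. The other loss term contributes $O(\lambda^p\|k\|_j^2)$. By Cauchy–Schwarz and (3.8), the gain terms contribute at most
$$C_0\Big(\int\varphi^2Q^+[\tau_j\otimes M]\Big)^{1/2}\Big(\int\tau_j\varphi^2\Big)^{1/2}\le\big(C_0N_j^{-1/2}+C\lambda^p\big)\|k\|_j^2$$
in absolute value. Taking $N$ large proves (3.4). ∎

**Lemma 5 (local theory).** *Data in $\mathscr S$ have a unique local regular solution, which depends continuously on the data in each $\mathcal X^{m',N'}$ with $m'\ge m$, $N'\ge N_m$. The solution continues as long as its $\mathcal X^{m,N_m}$ norm, $1/\rho$ and $1/T$ stay bounded.*

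*Proof.* Free transport is a strongly continuous group of isometries of $\mathcal X^{m',N'}$. The BGK operator is locally Lipschitz on the open subset where $\rho,T>0$, by the Sobolev product and composition rules. The Boltzmann operator is a bounded bilinear map: apply Step 2 above with purely polynomial weights. Picard iteration gives existence, uniqueness and continuous dependence.

By the Leibniz rule, Sobolev embedding and (3.5), the norm of $Q(f)$ with one more derivative, or with a larger weight, is at most $C(1+\text{the same norm of }f)$. Here $C$ depends only on the original norm and the lower bounds on $\rho,T$. Gronwall's lemma therefore propagates all norms.

Finally, the negative part satisfies $\frac d{dt}\iint f_-\le C\iint f_-$ on compact time intervals. This is because the negative part of the gain term is $0$ for BGK, and at most $CQ^+[f_-\otimes|f|]$ for Boltzmann. Hence $f\ge0$. ∎

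## 4. The energy estimate

Define the following functions of $(t,x)$:
$$X_j=\lambda^j|\nabla^jw|,\qquad G_j=\lambda^j\|\nabla^jg\|_j,\qquad G_*=\sum_{i\le m-d}\lambda^i\|\nabla^ig\|_{i+d}.$$
Here $\nabla^j$ is the full tensor of spatial derivatives. Symbols such as $X_{\le j}$ and $G_{<j}$ denote sums, and $X=X_{\le m}$, $G=G_{\le m}$. Put
$$E=\int\varpi(X^2+G^2)\,dx,\qquad\mathcal D=\int\varpi\big(\lambda^{-r}X^2+\nu G^2\big)\,dx,\qquad\mathcal N(t)=\sup_{[t_0,t]}E+\int_{t_0}^t\mathcal D.$$
Let $\mathbb B=\{|y|<R_0\}$. Norms on $\mathbb B$ are taken in the variable $y$.

**Proposition 6.** *Choose $m$, then $K$, then $N$ large, and then $\varepsilon$ small. If a regular solution satisfies $E\le\varepsilon^2$ on $[t_0,t]$, then*
$$\mathcal N(t)\lesssim E(t_0)+\int_{s(t_0)}^{s(t)}e^{2\beta s}\|w\|^2_{L^2(\mathbb B)}\,ds+o(1).\tag{4.1}$$
*The term $o(1)$ is independent of the solution and tends to $0$ as $t_0\uparrow0$. The lower bound on $m$ does not depend on $\beta$.*

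*Proof.* **Step 1: pointwise bounds.** Sobolev's inequality on balls of radius $c\lambda$ gives
$$X_{\le m-d}\lesssim\lambda^\beta E^{1/2}.\tag{4.2}$$
In particular $X_{\le m-d}\le1$.

Put $\mathfrak L=1+|\log\lambda|$. By (3.2), $(M/\mu_j)(1+\hat{\mathfrak e})^2\lesssim\mathfrak L^2$: use $M/\mu_j\le1$ for $\hat{\mathfrak e}\le C\mathfrak L$, and $M/\mu_j\le M/\tau_j$ otherwise. It follows that $|\nabla\log(\rho\mu_j)|\lesssim\mathfrak L^2/\lambda$. Thus the norms $\|\cdot\|_j$ at different points of a ball of radius $c\lambda/\mathfrak L^2$ are comparable. Apply Sobolev's inequality for Hilbert-valued functions on such balls. Since $\lambda^\beta\mathfrak L^d\lesssim1$, we obtain
$$G_*^2\lesssim E,\qquad\nu G_*^2\lesssim\mathcal D.\tag{4.3}$$

In a product of derivatives of total order at most $m+1$, at most one factor has order above $m-d$. If there is such a factor, the others have order at most $d$. Hence, for $\phi\in\mathsf S^\alpha$,
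$$|\nabla^i[\phi(t,x,w(t,x))]|\lesssim\lambda^{\alpha-i}(1+X_{\le i}),\qquad i\le m.\tag{4.4}$$
The same bound holds for $\|\nabla^i(\mathsf qM)\|_j$ if $\mathsf q\in\mathsf P^\alpha$. By (2.4) and (3.3), for $i<m$,
$$\lambda^{r+i}|\nabla^i\Gamma|\lesssim\sum_{i'\le i+1}\lambda^{i'}\|\nabla^{i'}g\|_m+X_{\le i}G_*,\qquad \lambda^{r+i}|\nabla^i(\partial_tw+\Gamma)|\lesssim1+X_{\le i+1}.\tag{4.5}$$
Thus $\lambda^{r+i}|\nabla^i\partial_tw|$ is $O(1)$ for $i<m-d$, and $O(1+X+G)$ for $i<m$. For small $\varepsilon$ we also have $\lambda^r|\partial_tw|\le C_0$.

**Step 2: transport of the weight.** Let $\Theta_j^0=W_j/(\rho M)$, so that $\Theta_j=\Theta_j^0M/\mu_j$. By (3.1),
$$\mathsf D\log\Theta_j=\frac M{\mu_j}\,\mathsf D\log\Theta_j^0+\frac{\tau_j}{\mu_j}\,N_j\frac{\mathsf D\bar T}{\bar T+\mathfrak e}.$$
We have $|\mathsf D\log\Theta^0_j|\lesssim\lambda^{-r}(1+\hat{\mathfrak e})^2$ and $|\mathsf D\bar T|/(\bar T+\mathfrak e)\lesssim\lambda^{-r}$. Therefore, uniformly in $z$,
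$$|\mathsf D\Theta_j|\lesssim\lambda^{-r}\mathfrak L^2\,\Theta_j,\qquad|\mathsf D\Theta_j-\mathsf D\Theta_j^0|\lesssim\lambda^{-r}(1+\hat{\mathfrak e})^2\,\frac{\tau_j}{\mu_j}\,\Theta_j^0.\tag{4.6}$$

**Step 3: the differentiated equation.** Let $\partial$ run over the components of $\nabla^j$. Put
$$V=\partial w,\qquad k=\partial g,\qquad h_M=M\psi\cdot V,\qquad h=h_M+k,\qquad E_j=\sum_\partial\iint\Theta_jh^2\,dz\,dx.$$
Since $\int\psi h\,dz=\rho HV$, (3.3) gives $E_j\asymp\int\varpi(X_j^2+G_j^2)\,dx$. Differentiating (2.3) gives
$$\mathsf Dh+\mathcal Lk=\mathcal R:=\mathsf D(M\psi)\cdot V-[\partial,M\psi]\cdot\mathsf Dw-\partial(M\Xi)-[\partial,\mathcal L]g+\partial\mathcal Q.\tag{4.7}$$
We claim that
$$\mathsf r:=\lambda^j\|\mathcal R\|_j\lesssim\lambda^{-r}(1+X+G)+\nu G_{<j}+\nu(X+G)G_*.\tag{4.8}$$

The first three terms of $\mathcal R$ contribute $O(\lambda^{-r}(1+X+G))$, by (4.4)–(4.5). So do all terms containing $\bar g$, because they are supported where $\lambda\asymp1$.

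In $[\partial,\mathcal L]g$, some number $i\ge1$ of derivatives fall on $\nu$ or $M$. Such a term contributes $O(\nu(1+X_{\le i})\lambda^{j-i}\|\nabla^{j-i}g\|_j)$. If $i\le m-d$, this is $O(\nu G_{<j})$. If $i>m-d$, then $j-i<d$ and $j-i+d\le j$, so it is $O(\nu G_{<j}+\nu XG_*)$.

Finally, consider $Q(\nabla^ig,\nabla^{j-i}g)$ with $i\le j-i$, and apply (3.5). If $j-i\le m-d$, both $m$-norms are controlled by $G_*$. Otherwise $i<d$ and $i+d\le j$, so $\lambda^i\|\nabla^ig\|_j\lesssim G_*$. In both cases the contribution is $O(\nu GG_*)$. This proves (4.8).

Define
$$\mathrm{Err}=\lambda^{\kappa/2-r}(1+X^2+G^2)+\nu G_*^2(X^2+G^2).$$
Then $\nu^{-1}\mathsf r^2\lesssim\nu G_{<j}^2+\mathrm{Err}$.

**Step 4: velocity integrals.** We have
$$\frac{dE_j}{dt}=\sum_\partial\iint\Big((\mathsf D\Theta_j)h^2+2\Theta_jh(\mathcal R-\mathcal Lk)\Big)dz\,dx.$$
All integrals converge because $\Theta_j$ grows polynomially. We estimate the $z$-integrals, summed over $\partial$, in units of $W_j\lambda^{-2j}\asymp\varpi$.

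- By (3.4), the term $-2\Theta_jk\mathcal Lk$ gives at most $-2c_1\nu G_j^2+C\nu\lambda^pG_j^2$.
- By (4.6), the terms $(\mathsf D\Theta_j)(2h_Mk+k^2)+2\Theta_jk\mathcal R$ give $O\big(\lambda^{-r}\mathfrak L^2(X_j+G_j)G_j+\mathsf rG_j\big)$.
- In the remaining terms, $(\mathsf D\Theta_j)h_M^2+2\Theta_jh_M(\mathcal R-\mathcal Lk)$, replace $\Theta_j$ by $\Theta_j^0$. By (3.3) and (4.6), the error is $O\big(\lambda^{2p-r}X_j^2+\lambda^pX_j(\mathsf r+\nu G_j)\big)$.

Recall that $\nu\lambda^p\lesssim\lambda^{\kappa-r}$ and $\lambda^\kappa\mathfrak L^4\lesssim\lambda^{\kappa/2}$. By Young's inequality, all these errors together are at most $\frac12c_1\nu G_j^2+C(\nu G_{<j}^2+\mathrm{Err})$.

Now $\Theta_j^0h_M=W_j\rho^{-1}\psi\cdot V$ is a collision invariant, so its integral against $\mathcal Lk$ vanishes. By (2.2),
$$\int(\mathsf D\Theta_j^0)h_M^2\,dz\le V\cdot H(\partial_tW_j+A^l\partial_lW_j)V+C_0\lambda^{-r}W_j|V|^2.$$
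By (4.7), $\int\psi\mathcal R\,dz=\int\psi\,\mathsf Dh\,dz$. Using (2.2) and the derivative of (2.4), we get
$$\int\psi\mathcal R\,dz=\int\psi\,\big(\mathsf D(M\psi)\cdot V\big)dz-\rho H\big([\partial,A^l]\partial_lw+\partial\mathcal B\big)+\Big(\int\psi\,v_l\partial_lk\,dz-\rho H\partial\Gamma\Big).$$
The first term is bounded by $C_0\rho\lambda^{-r}|V|$. In the last bracket the derivatives of order $j+1$ cancel. As in (4.5), that bracket is $O(\rho\lambda^{-r-j}(G_{\le j}+XG_*))$. Young's inequality bounds its contribution in the same way as the errors above. We obtain
$$\frac{dE_j}{dt}+c\int\varpi\nu G_j^2\le\int\mathcal F_j+C\int\varpi\big(\nu G_{<j}^2+\mathrm{Err}\big),\tag{4.9}$$
where
$$\mathcal F_j=\sum_\partial\Big\{V\cdot H(\partial_tW_j+A^l\partial_lW_j)V-2W_jV\cdot H\big([\partial,A^l]\partial_lw+\partial\mathcal B\big)\Big\}+C_0\lambda^{-r}W_j|\nabla^jw|^2.$$

**Step 5: the fluid terms.** On $|x|\ge\sigma$, every term of $\mathcal F_j$ is $O(\varpi\,\mathrm{Err})$. On $|x|\le\sigma$ we use $\mathcal B(t,x,0)=0$. Put $\mathcal Y_j=\int\varpi\lambda^{-r}X_j^2\,dx$. Since $|\nabla\lambda|\lesssim1$, integration by parts gives $\mathcal Y_j\lesssim\mathcal Y_{j-1}^{1/2}(\mathcal Y_j+\mathcal Y_{j+1})^{1/2}$. Hence
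$$\mathcal Y_j\le\zeta\mathcal Y_m+C_\zeta\mathcal Y_0\qquad(j<m,\ \zeta>0).\tag{4.10}$$

*Order $m$.* The principal part of $[\partial,A^l]\partial_lw$ consists of the $m$ terms in which exactly one derivative falls on $A^l$. The principal part of $\partial\mathcal B$ is $(\nabla_w\mathcal B)V$, which is bounded by $C_0\lambda^{-r}|V|$. Drop the other parts, and replace $H,A^l$ by $\mathrm{Id},\bar A^l$. By (4.2) and (4.4), this changes $\mathcal F_m$ by $O(\varpi\lambda^{-r}X_m(\varepsilon X_m+X_{<m})+\varpi\,\mathrm{Err})$.

The commutator term then equals $-2mW_m$ times (2.5), summed over all derivatives $Y$ of $w$ of order $m-1$. Integrate the bracket in (2.5) by parts over $\mathbb T^d$. It contributes $O(\int\varpi\lambda^{-r}X_{m-1}X_m)$. On $|x|\le\sigma$, what remains is at most
$$\Big(2m\big(\mathsf D^+\log\lambda+\Lambda^{-r}\mathfrak g\big)+C_0\lambda^{-r}\Big)\varpi X_m^2\le(C_0-2m\eta_1)\,\varpi\lambda^{-r}X_m^2,$$
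by (2.1). Fix $m$ with $2m\eta_1\ge C_0+2$. For small $\varepsilon$, (4.10) gives
$$\int\mathcal F_m\le-\mathcal Y_m+C\mathcal Y_0+C\int\varpi\,\mathrm{Err}.$$

*Orders $0<j<m$.* The product bounds of Step 1 give $\int\mathcal F_j\lesssim\mathcal Y_{\le j}+\int\varpi\,\mathrm{Err}$.

*Order $0$.* On $|x|\le\sigma$,
$$\mathcal F_0\le\big(K\mathsf D^+\vartheta+(C_0+C\varepsilon)\lambda^{-r}\big)W_0|w|^2.$$
Fix $K$ with $K\eta_1\ge C_0+2$. By (2.1),
$$\int\mathcal F_0\le-\mathcal Y_0+C\mathcal Y_{\mathbb B}+C\int\varpi\,\mathrm{Err},\qquad\mathcal Y_{\mathbb B}:=\int_{|x|<R_0\Lambda}\varpi\lambda^{-r}|w|^2dx.$$

**Step 6: summation.** Choose $1=\mathsf a_m\ll\mathsf a_{m-1}\ll\dots\ll\mathsf a_1$, so that each term $\nu G_i^2$, $i\ge1$, on the right of (4.9) is absorbed by the estimate of order $i$. Apply (4.10) to the intermediate $\mathcal Y_j$. Then choose $\mathsf a_0$ large enough to absorb $\nu G_0^2$ and $\mathcal Y_0$. The functional $\mathbf E=\sum\mathsf a_jE_j\asymp E$ satisfies
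$$\mathbf E'+c\mathcal D\lesssim\mathcal Y_{\mathbb B}+\int\varpi\,\mathrm{Err}.$$
We have $\lambda^{\kappa/2-r}\le\zeta\lambda^{-r}+C_\zeta$ and $\lambda^{-r}\lesssim\nu$. Together with (4.3), this gives
$$\int\varpi\,\mathrm{Err}\lesssim\int\lambda^{\kappa/2-2\beta-r-d}dx+(\zeta+\varepsilon^2)\mathcal D+C_\zeta E.$$
The first term is integrable over $t\in[-1,0)$. Indeed, $\kappa/2>2\beta$, and the set $\{\lambda\le2^{-i}\}$ has space-time measure $O(2^{-i(r+d)})$. Also $\mathcal Y_{\mathbb B}\,dt=e^{2\beta s}\|w\|_{L^2(\mathbb B)}^2ds$. Absorb the multiple of $\mathcal D$ and apply Gronwall's lemma on a time interval of length at most $1$. This proves (4.1). ∎

## 5. Proof of Theorem 2

### 5.1 The linearized Euler flow in the core

Assume $2R_0\Lambda(t_0)\le\sigma$. On $\mathbb B$ the background is exactly self-similar, so (2.4) takes the form
$$\partial_sw=Lw+F,\qquad L=-\big(y_l+\hat A^l(y)\big)\partial_{y_l}-\hat{\mathcal B}(y).$$
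Here $\hat A^l=\Lambda^{r-1}\bar A^l$ and $\hat{\mathcal B}=\Lambda^r\nabla_w\mathcal B|_{w=0}$ do not depend on $s$. The forcing $F$ consists of $-\Lambda^r\Gamma$ and terms at least quadratic in $(w,\nabla w)$. Put $\mathcal H=H^{m-1}(\mathbb B)$. By (4.2)–(4.5), if $E\le\varepsilon^2$ then
$$\|F\|_{\mathcal H}\lesssim\varepsilon\|w\|_{H^m(\mathbb B)}+\|G\|_{L^2(\mathbb B)}.$$
Since $\lambda=\Lambda$ and $\nu\asymp\Lambda^{-r-\kappa}$ on $\mathbb B$, it follows that
$$e^{\beta s}\|F\|_{\mathcal H}\lesssim\varepsilon,\qquad e^{2\beta s}\|F\|_{\mathcal H}^2\,ds\lesssim(\varepsilon^2+\Lambda^\kappa)\,\mathcal D\,dt.\tag{5.1}$$

The operator $L$ is symmetric hyperbolic. Its boundary matrix $(y_l+\hat A^l)y_l/R_0$ is at least $3R_0/4$, so all characteristics leave $\mathbb B$. The $L^2$ estimate therefore gives uniqueness without boundary conditions. Existence follows by extending the coefficients and data to $\mathbb R^d$, solving, and restricting. We obtain a strongly continuous semigroup $S(s)$ on $\mathcal H$, for which Duhamel's formula holds and $\|S(s)w\|_{L^2}\le e^{Cs}\|w\|_{L^2}$.

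Differentiate $\partial_sw=Lw$ exactly $m-1$ times. The commutator with $y\cdot\nabla$ contributes $-2(m-1)\|\nabla^{m-1}w\|_{L^2}^2$. For the commutator with $\hat A^l$, use (2.5) and $\mathfrak g\le1-\eta$. Integrating the bracket in (2.5) by parts now produces a boundary term $O(\int_{\partial\mathbb B}|\nabla^{m-2}w||\nabla^{m-1}w|)$. It is controlled by the outflow term and the trace inequality $\|\nabla^{m-2}w\|^2_{L^2(\partial\mathbb B)}\lesssim\|w\|_{H^{m-2}}\|w\|_{\mathcal H}$. After interpolation,
$$\frac d{ds}\|\nabla^{m-1}w\|_{L^2}^2\le\big(C_0-2(m-1)\eta\big)\|\nabla^{m-1}w\|_{L^2}^2+C\|w\|^2_{L^2}.$$
Require also that $2(m-1)\eta\ge C_0+2$. Then
$$\|S(s)w\|_{\mathcal H}\le Ce^{-s}\|w\|_{\mathcal H}+Ce^{Cs}\|w\|_{L^2}.$$

The embedding $\mathcal H\subset L^2(\mathbb B)$ is compact. By Hennion's theorem [11], this inequality implies that the essential spectral radius of $S(1)$ is at most $e^{-1}$. We can therefore fix $\beta\in(0,\min(1,\kappa/4))$ so that the circle of radius $e^{-\beta}$ misses the spectrum of $S(1)$.

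Let $\Pi$ be the Riesz projection for the spectrum outside this circle. It is real, has finite rank, and commutes with $S(s)$. On its range $S$ extends to a group. For some $\varsigma>0$ and all $s\ge0$,
$$\|S(s)(1-\Pi)\|\lesssim e^{-(\beta+\varsigma)s},\qquad\|S(-s)\Pi\|\lesssim e^{(\beta-\varsigma)s}.\tag{5.2}$$

### 5.2 Choice of the data

By density, there is a finite-dimensional space $\mathcal V\subset C_c^\infty(\{|y|<2R_0\};\mathbb R^{n+2})$ which, after restriction to $\mathbb B$, is mapped by $\Pi$ isomorphically onto its range. Fix a norm on $\mathcal V$, and let $s_0=s(t_0)$. For $\alpha\in\mathcal V$ with $|\alpha|\le\varepsilon^{3/2}$, take the data
$$w(t_0,x)=e^{-\beta s_0}\alpha(e^{s_0}x),\qquad g(t_0)=0.$$
Then $E(t_0)\lesssim\varepsilon^3$. The function $f(t_0)$ is a local Maxwellian with $|w|\le1$ on $|x|\le\sigma$, and equals $\bar f(t_0)$ elsewhere. So it satisfies assertion 1 of Theorem 2. By Lemma 5, the solution continues on $[t_0,0)$ as long as $\mathcal N\le\varepsilon^2$.

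Let $0\le\chi_2\le1$ be continuous, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. Put $\tilde F_\alpha=\chi_2(\mathcal N/\varepsilon^2)F$, extended by zero once $\mathcal N$ reaches $\varepsilon^2$. Take $|t_0|$ so small that $\Lambda(t_0)^\kappa\le\varepsilon^2$. By (5.1),
$$\|e^{\beta s}\tilde F_\alpha\|_{L^2(s_0,\infty;\mathcal H)}\lesssim\varepsilon^2.\tag{5.3}$$
Define $\alpha'\in\mathcal V$ by
$$\Pi\alpha'=-e^{\beta s_0}\int_{s_0}^\infty S(s_0-s)\Pi\tilde F_\alpha(s)\,ds.$$
By (5.2)–(5.3), $|\alpha'|\le C\varepsilon^2\le\varepsilon^{3/2}$.

For each $s$, the function $\tilde F_\alpha(s)$ is continuous in $\alpha$. Up to the time at which $\mathcal N=\varepsilon^2$, this follows from Lemma 5. At later times $\tilde F$ vanishes for all nearby data, because $\mathcal N$ is nondecreasing. By the first bound in (5.1) and dominated convergence, $\alpha\mapsto\alpha'$ is continuous. Brouwer's theorem gives a fixed point.

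For this fixed point, as long as $\mathcal N\le\varepsilon^2/2$ we have
$$w(s)=S(s-s_0)(1-\Pi)w(s_0)+\int_{s_0}^sS(s-s')(1-\Pi)\tilde F_\alpha\,ds'-\int_s^\infty S(s-s')\Pi\tilde F_\alpha\,ds'.$$
By (5.2), (5.3) and Young's convolution inequality, $\int e^{2\beta s}\|w\|_{\mathcal H}^2\,ds\lesssim\varepsilon^3$ on this time interval. Proposition 6 then gives $\mathcal N\le C\varepsilon^3+o(1)$. Choose $\varepsilon$, and then $|t_0|$, so small that this is at most $\varepsilon^2/4$.

Thus $\mathcal N$ never reaches $\varepsilon^2/2$, and the solution exists on $[t_0,0)$. Assertion 2 follows from (4.2). ∎

**Remark.** For BGK, Duhamel's formula writes $f$ as a convex combination of values of $f(t_0)$ and $M$ along characteristics. So $f$ stays bounded up to the blow-up time, and $f(t)\in\mathscr S$ for $t<0$. In case (B) it belongs to the class $C_tW_q^{1,\infty}$, $q>5$, of [8]. It is unique in that class by the Lipschitz estimate [8, Lemma 2.3]. These data therefore have no global strong solution in that sense.

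## 6. Proof of Theorem 3

The notation in this section is local. We solve the isothermal limit $\ell=\infty$ and then perturb. As in [15,6], a smooth crossing of the sonic point is found between two consecutive resonances of its Taylor series. In the variables below, a cubic barrier suffices.

We use the Briot–Bouquet theorem [12]. If $\mathfrak F$ is analytic, $\mathfrak F(0,0)=0$, and the *exponent* $\partial_y\mathfrak F(0,0)$ is not a positive integer, then $qy'=\mathfrak F(q,y)$ has a unique analytic solution with $y(0)=0$. This solution depends continuously on parameters, with a locally uniform radius of convergence.

### 6.1 Reduction to a scalar equation

Put $\epsilon=1/\ell$ and $r=1+\epsilon\omega$. For a radial profile with radial velocity $U(R)$, set
$$P=1+U',\qquad Y=1+U/R,\qquad 1+q=(R+U)^2/\Sigma^2,\qquad J=P+4Y+\omega-5.$$
Let a dot denote $R\,d/dR$. In dimension $5$, (1.3) becomes
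$$\dot Y=P-Y,\qquad Y\dot q=2(1+q)(P+\epsilon J),\qquad J=(1+q)\big(P-1+\epsilon\omega(1-1/Y)\big).\tag{6.1}$$
Conversely, a solution of (6.1) with $Y>0$ and $q>-1$ gives a solution of (1.3) through
$$U=R(Y-1),\qquad\Sigma=\frac{RY}{\sqrt{1+q}},\qquad\text{and then}\quad\Sigma'=-\frac{\epsilon J}{\sqrt{1+q}}.\tag{6.2}$$
The origin corresponds to $q=-1$ and the sonic point to $q=0$.

For $\epsilon=0$, the last equation in (6.1) reads $4Y=4-\omega+q(P-1)$. On compact sets where this quantity and $P$ are positive, and for small $\epsilon$, it determines an analytic function $Y(q,P)$ with $\partial_PY=q/(4+O(\epsilon))$. The other two equations then give
$$q(1+q)\frac{dP}{dq}=\mathfrak F(q,P;\omega,\epsilon),\tag{6.3}$$
with $\mathfrak F$ analytic. At $\epsilon=0$ we have $P\mathfrak F=2Y(P-Y)-(1+q)P(P-1)$.

Introduce a parameter $k\in[4,5]$ and a new unknown $y$ by
$$k=2b^2,\quad b>0,\qquad a=2b(b-1),\qquad\omega=4-\frac{4b}{1+a},\qquad P=\frac{1-y}{1+a}.$$
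Then $1.39<\omega<1.78$. At $\epsilon=0$ we have $(1+a)Y=b-q(a+y)/4$, and (6.3) becomes
$$q(1+q)(1-y)y'=F(q,y):=(k-1)y+y^2-\frac q2(a+y)(1+2b-y)+\frac{q^2}8(a+y)^2.\tag{6.4}$$
Direct differentiation shows that
$$\partial_qF<0\quad\text{if }-a<y<1\text{ and }q(a+y)<4b.\tag{6.5}$$
In §§6.2–6.4 we take $\epsilon=0$.

### 6.2 The series at the sonic point

Let $y=\sum_{j\ge1}y_jq^j$, write $[\,\cdot\,]_j$ for the coefficient of $q^j$, and put $c=(1+2b-a)/2$. The coefficient of $q^j$ in $q(1+q)(1-y)y'-F$ is $(j+1-k)y_j+\mathcal R_j$. Here $\mathcal R_1=a(1+2b)/2$, and for $j\ge2$,
$$\mathcal R_j=(j-1+c)y_{j-1}-\Big(\frac j2+1\Big)[y^2]_j-\frac j2[y^2]_{j-1}-\frac18[(a+y)^2]_{j-2}.\tag{6.6}$$
For $4<k<5$ the exponent $k-1$ is not an integer. So there is an analytic solution $y_{\rm an}$, with $y_j=\mathcal R_j/(k-1-j)$. Its cubic Taylor polynomial is $\bar y=\alpha q-\beta q^2-\theta q^3$, where
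$$\alpha=\frac{b(1+2b)}{2(b+1)},\qquad(k-3)\beta=\alpha(2\alpha-1-c)+\frac{a^2}8,\qquad(k-4)\theta=-\mathcal R_3=\frac32\alpha^2+\frac{a\alpha}4-\beta(5\alpha-2-c).$$

The quantities $\alpha,a,c$ are monotone in $k$, and their endpoint values give
$$1.12<\alpha<1.28,\qquad1.17<a<1.84,\qquad1<c<1.33.$$
Moreover, $2\alpha-1-c=\frac{k-5}2+\frac1{b+1}$ lies between $-0.12$ and $(k-4.17)/2$. Hence
$$0<0.171-1.28\cdot0.12\le(k-3)\beta\le0.64\,(k-4.17)_++0.424\le(k-3)/2.$$
Thus $0<\beta\le\frac12$. It follows that $-\mathcal R_3\ge\frac32\alpha^2-\frac94\alpha+\frac32>0.8$, and so $\theta>0.8$.

Let $q_m$ be the positive critical point of $\bar y$. On $[0,q_m]$ we have $2\beta q+3\theta q^2\le\alpha$. In particular $q_m<0.74$, and $\bar y<1$ on $[0,q_m]$. We claim that
$$q(1+q)(1-\bar y)\bar y'-F(q,\bar y)\ge q^4/2\qquad(0\le q\le q_m).\tag{6.7}$$
By (6.6), the left side is $\sum_{j=4}^8\bar{\mathcal R}_jq^j$, where
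$$\begin{aligned}
\bar{\mathcal R}_4=\mathcal R_4&=\theta(6\alpha-3-c)+\beta(4\alpha-3\beta+a/4)-\alpha^2/8,\\
\bar{\mathcal R}_5&=\theta(5\alpha-7\beta+a/4)-\tfrac52\beta^2+\alpha\beta/4,\\
\bar{\mathcal R}_6&=\theta(-4\theta-6\beta+\alpha/4)-\beta^2/8,\\
\bar{\mathcal R}_7&=-\theta(\tfrac72\theta+\beta/4),\qquad\bar{\mathcal R}_8=-\theta^2/8.
\end{aligned}$$
After division by $q^4$, the terms without $\theta$ sum to at least $\beta(4\alpha-6\beta)-\alpha^2/8\ge-\alpha^2/8$. For the other terms use
$$4\theta q^2\le\tfrac43(\alpha-2\beta q),\qquad 6\beta q+\tfrac72\theta q^2+\tfrac14\beta q^2+\tfrac18\theta q^3\le\tfrac{25}8\alpha.$$
They sum to at least
$$\theta\Big[\tfrac{14}3\alpha-3-c+q\big(\tfrac{15}8\alpha-\tfrac{13}3\beta+\tfrac a4\big)\Big]\ge0.89\,\theta.$$
Since $0.89\cdot0.8-1.28^2/8>\frac12$, this proves (6.7). We record that
$$\mathcal R_3<-0.8,\qquad\mathcal R_4\ge1/2.\tag{6.8}$$

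### 6.3 The exterior

Let $4<k<5$. By (6.8), $y_4<0$, so $0<y_{\rm an}<\bar y$ for small $q>0$. By (6.7), $y_{\rm an}$ cannot reach $\bar y$ on $(0,q_m]$.

Suppose that $y_{\rm an}'>0$ throughout $(0,q_m]$. Then $0<y_{\rm an}(q_m)<\bar y(q_m)$. We have $F(q_m,0)<0$, and $F(q_m,\bar y(q_m))<0$ by (6.7). Since $F$ is convex in $y$, it follows that $y'_{\rm an}(q_m)<0$, a contradiction.

So $y_{\rm an}'$ has a first zero $q_1\le q_m$, with value $y^*\in(0,1)$. By (6.5), this is a strict local maximum. The inequality $Y>0$, which is equivalent to $q(a+y)<4b$, persists while $P>0$ because $\dot Y=P-Y$. At any later point with $y=y^*$, (6.5) therefore gives $F<F(q_1,y^*)=0$. Hence $y_{\rm an}\le y^*$ from then on. So $P$, and therefore $Y$, are bounded below by positive constants.

The equation $\dot Y=1-Y+(4Y+\omega-4)/q$ is linear in $Y$, and $q$ increases. So the solution of (6.1) exists for all larger $R$. Since $\Sigma$ is constant and $(R+U)'=P$, we have $q\to\infty$. It follows that $(Y,P)\to(1,1)$.

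### 6.4 The interior

At $q=-1$, equation (6.3) has the equilibrium $P=Y=1-\omega/5$. It corresponds to $y_-=(4-a-4b)/5\in(-a,0)$, and its exponent is $-5/2$. Let $y_{\rm in}$ be the analytic solution through this point. Differentiating (6.4) gives
$$\tfrac72(1-y_-)\,y_{\rm in}'(-1)=-\partial_qF(-1,y_-)>0.$$
For $-1<q<0$ we have $F(q,y_-)<0<F(q,0)$ and $q(1+q)<0$. Hence $y_-<y_{\rm in}<0$ on $(-1,0)$, and $P,Y$ are bounded below there.

On $[-\frac12,0)$, equation (6.4) reads
$$qy'=\frac{k-1+y}{(1+q)(1-y)}\,y+O(q).$$
The coefficient of $y$ has a positive lower bound for $y_-\le y\le0$, and it is at least $2$ for $-\frac13\le y\le0$. Thus $y_{\rm in}\to0$ as $q\uparrow0$, and then $|y_{\rm in}|\le C|q|$, uniformly for $k\in[4,5]$.

Let $j\in\{3,4\}$, and let $k\in(4,5)$ be such that $\iota=k-1-j$ satisfies $|\iota|\le\frac12$. Put $\zeta=q^{-j}(y_{\rm in}-\sum_{i<j}y_iq^i)$. The coefficients $y_i$ with $i<j$ are bounded. So, on a fixed interval $[q_0,0)$ and uniformly in $k$,
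$$q\zeta'=(\iota+O(q))\,\zeta-\mathcal R_j+O(q).$$
Using an integrating factor, we obtain
$$(1+O(q))\,\zeta=\mathcal R_j/\iota+C_k|q|^\iota+O(q),$$
again with uniform error terms. Evaluation at $q_0$ gives $C_k|q_0|^\iota=-\mathcal R_j/\iota+O(1)$. By (6.8), $C_k>0$ when $j=3$ and $k$ is close to $4$. Likewise $C_k>0$ when $j=4$ and $k$ is close to $5$.

Since $y_j=\mathcal R_j/\iota$, in both cases $(y_{\rm in}-y_{\rm an})/q^j>0$ for small $q<0$. We can therefore fix $4<k_1<k_2<5$ such that, for small $q<0$,
$$y_{\rm in}<y_{\rm an}\ \text{ at }k=k_1,\qquad y_{\rm in}>y_{\rm an}\ \text{ at }k=k_2.\tag{6.9}$$

### 6.5 Finite $\ell$

Let $k\in[k_1,k_2]$ and let $\epsilon>0$ be small. The equilibria of (6.3) at $q=-1$ and $q=0$ persist, and their exponents stay away from the positive integers. The two analytic solutions therefore persist and depend continuously on $(k,\epsilon)$.

Compare them at a fixed small negative value of $q$. Distinct solutions cannot cross, so the signs in (6.9) hold there for $\epsilon=0$, and hence for small $\epsilon$. The intermediate value theorem gives a value $k(\epsilon)$ for which the two solutions coincide. The resulting solution is analytic from $q=-1$ through the sonic point. Since $\dot q>0$, it is analytic in $R$ across that point.

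*The origin.* At $q=-1$ we have $P=Y$ and $J=0$, so $\dot q=2(1+q)(1+O(1+q))$. Hence $1+q$ is an analytic function of $R^2$ with a simple zero. By (6.2), the profile is smooth at the origin and $\Sigma(0)>0$.

*Infinity.* Put $Z=(1+q)^{-1/2}$. Then
$$P=1+\frac{Z^2(4Y+\omega-4)-\epsilon\omega(1-1/Y)}{1-Z^2},\qquad\dot Z=-Z\,\frac{P+\epsilon J}Y,\qquad\dot Y=P-Y.$$
This is an analytic autonomous system near $(Z,Y)=(0,1)$, with linear part $-r\,\mathrm{Id}$. It has an attracting neighbourhood that is uniform in $k$ and small $\epsilon$. By §6.3, compactness of $[k_1,k_2]$ and continuous dependence, our solution enters this neighbourhood. Therefore $Z\asymp R^{-r}$, and $Z$, $Y-1$ and all their dot derivatives are $O(R^{-r})$. By (6.2), the first two conditions in (1.4) hold.

*Repulsivity.* The eigenvalues of $\mathrm{Id}+\nabla U$ are $P$ and $Y$. They have a positive lower bound independent of small $\epsilon$. The function $J$ is uniformly bounded, and $J=O(1+q)$ near the origin. So (6.2) gives $|\nabla\Sigma|=O(\epsilon)$, and the last condition in (1.4) holds.

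Finally, $\ell(r-1)=\omega\in(4/3,2)$. ∎
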